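\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Calder\'on problem with partial data for elasticity]{Calder\'on inverse problem with partial data for the elasticity system on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the displacement-to-traction map of isotropic linear elasticity, measured on any open subset of the boundary, determines a smooth compact connected Riemannian manifold of dimension $n\geq3$ up to isometry, together with both Lam\'e parameters and a scalar potential. For a body in $\R^3$, measurements at one frequency on an arbitrarily small patch therefore determine its shape, its elastic moduli and, if the frequency is not zero, its density.
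\end{abstract}
\maketitle

\section{Introduction}

Calder\'on's problem \cite{Ca} asks whether an elliptic operator can be recovered from the Cauchy data of its solutions. In its strongest form the data are known only on an open subset $\Gamma$ of the boundary, and the manifold is one of the unknowns. Guillarmou and Tzou \cite{GT} raise this question for $\Delta_g+V$ and, building on \cite{Bu,IUY}, recover $V$ on a given Riemann surface. With full data the surface can be recovered too \cite{CLT}. In dimension at least three the answer is positive for analytic coefficients \cite{LU,CLLT}, and the recent preprint \cite{OA1} treats the Laplacian of a smooth metric.

This paper answers the question for the system of elasticity, whose principal part is not scalar. By a \emph{medium} on a manifold $M$ of dimension $n\geq3$ we mean a smooth metric $g$ and smooth real functions $\lambda,\mu,V$ with
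\[\mu>0,\qquad \kappa:=\lambda+2\mu/n>0.\]
For a vector field $u$, let $\Def u$ be the symmetric part of $\nabla u$. The elasticity operator $P$ is the operator associated with the form
\[\mc E(u,v)=\int_M\big(2\mu\langle\Def u,\Def v\rangle+\lambda\dv u\,\dv v+V\langle u,v\rangle\big)\,{\rm dv}_g .\]
A body of density $\varrho$ vibrating at frequency $\omega$ corresponds to $V=-\omega^2\varrho$. We assume that $0$ is not a Dirichlet eigenvalue of $P$, which is automatic if $V\geq0$. The Dirichlet-to-Neumann map is
\[\mc Nf=2\mu(\Def u)\nu+\lambda(\dv u)\nu,\qquad Pu=0,\quad u|_{\pl M}=f,\]
where $\nu$ is the exterior unit normal.

Consider first the \emph{full data} problem for a known Euclidean domain. In $\R^3$, uniqueness of $\lambda,\mu$ was proved by Nakamura--Uhlmann \cite{NU1} and Eskin--Ralston \cite{ER} for $\mu$ close to a constant, and this restriction is removed in the preprint \cite{OA2}. The planar case is due to Imanuvilov--Yamamoto \cite{IY}.

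For \emph{partial data}, the results we know in dimension three need special coefficients, such as constant $\mu$ \cite{IUY2} or piecewise constant moduli \cite{BFV}. The Taylor series of $\lambda,\mu$ at the boundary are determined in \cite{NU2}, and in \cite{TL} on a known Riemannian manifold. We prove the following.

\begin{theorem}\label{main}
For $j=1,2$, let $M_j$ be a compact connected smooth manifold with boundary, of dimension $n\geq3$, with a medium $(g_j,\lambda_j,\mu_j,V_j)$ as above. Let $\Gamma$ be a non-empty open subset of both boundaries on which $g_1$ and $g_2$ induce the same metric, and identify $TM_j|_\Gamma$ with $T\Gamma\oplus\R\nu$. If
\[\mc N_1f=\mc N_2f\ \text{ on }\Gamma\quad\text{for all smooth $f$ with compact support in }\Gamma,\]
then there is a diffeomorphism $F:M_1\to M_2$ with $F|_\Gamma={\rm Id}$ and
\[F^*g_2=g_1,\qquad\lambda_2\circ F=\lambda_1,\qquad\mu_2\circ F=\mu_1,\qquad V_2\circ F=V_1 .\]
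\end{theorem}

There is no assumption on the topology or on the geometry, and no smallness condition. Unlike for $\Delta_g+V$, there is no conformal ambiguity. An isometry between connected Euclidean domains is a rigid motion, so we obtain:

\begin{coro}
Let $\Omega_1,\Omega_2\subset\R^n$, $n\geq3$, be bounded connected smooth domains which coincide near a common open boundary piece $\Gamma$. Equip them with media for the Euclidean metric. If the Dirichlet-to-Neumann maps agree on $\Gamma$, then $\Omega_1=\Omega_2$, $\lambda_1=\lambda_2$, $\mu_1=\mu_2$ and $V_1=V_2$.
\end{coro}

To our knowledge the corollary is new even for a known ball in $\R^3$ and $V=0$. Our proof does not cover $n=2$.

The general plan comes from \cite{OA1}. One continues towards the diagonal a kernel which solves the first equation in one variable and the second equation in the other. Its flux transfers solutions from one medium to the other, and the radius at which the flux is computed is decreased by a bootstrap. We use no result of \cite{OA1}. The transfer there is bounded uniformly in the radius, by an analysis in spherical harmonics, and this bound closes the bootstrap. For elasticity we have to work with the pair $(u,\dv u)$, which costs powers of the radius. We therefore use two different arguments, which tolerate any fixed power.

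The first, in Section \ref{secdiag}, is a multiplier estimate of Morawetz--Pestov type for the ultrahyperbolic operator obtained by subtracting the two equations. Its positivity comes from a conformal metric of negative curvature. It shows that the transfer almost annihilates solutions vanishing to high order at a point. The second, in Section \ref{sectransfer}, is a descent through the orders of vanishing by systems of finite type. It shows that the transfer is then almost of order zero. The local identifications are glued in Section \ref{secident} by means of Green kernels, as in \cite{LU,OA1}. The joint determination of the metric and the coefficients at the boundary is in the Appendix.

\section{The elasticity system and the jets of its solutions}

\subsection{Reduction to a scalar principal part}
We work in a chart and regard vector fields as $\R^n$-valued functions. The positive Laplacian $\Delta_g$ acts on each component. The following reduction is classical, see \cite{AITY}. We have
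\[Pu=\mu\nabla^*\nabla u-(\lambda+\mu)\nabla\dv u+\text{terms of order}\leq1\text{ in }u .\]
Since $2\dv\Def u=-\nabla^*\nabla u+\nabla\dv u+{\rm Ric}\,u$, the function $\dv Pu-(\lambda+2\mu)\Delta_g\dv u$ is a linear combination of $\nabla^*\nabla u$ and of derivatives of order $\leq1$ of $u$ and $\dv u$. The first formula eliminates $\nabla^*\nabla u$. So, for a constant $\Theta\geq1$ to be fixed later, there is a first order operator $J'$ with
\begin{equation}\label{prolong}
\mc LJ=J'P,\qquad Ju:=(u,\Theta\dv u),\qquad\mc L=\Delta_g+B^i\pl_i+B_0 ,
\end{equation}
where $B^i,B_0$ are smooth matrices. In particular solutions of $Pu=0$ have the unique continuation property, from open sets and from Cauchy data.

If $g(0)$ is the Euclidean metric, the \emph{dilated medium} has coefficients $g_{ij}(\sigma z)$, $\lambda(\sigma z)$, $\mu(\sigma z)$, $\sigma^2V(\sigma z)$. As $\sigma\to0$ it converges in $C^\infty_{\rm loc}$ to a constant medium with $V=0$. In the limit the only first order term of $\mc L$ comes from $(\lambda+\mu)\nabla\dv u$. Thus, on a given compact set, the $B^i$ are as small as we wish if $\Theta$ is large and then $\sigma$ is small.

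\subsection{Jets of solutions}
Let $E_k(z)$ be the space of pairs $(a,p)$ of homogeneous polynomials of degree $k$, with values in $\R^n$ and $\R$, which are harmonic for the constant metric $g(z)$ and satisfy $\sum\pl_ia^i=0$. If $Pu=0$ and $Ju=O(|\cdot-z|^k)$, we call the Taylor term of degree $k$ of $Ju$ at $z$ the \emph{leading part} of $u$. By \eqref{prolong} it belongs to $E_k(z)$.

\begin{lemma}\label{onto}
For $\eta\in\C^n\setminus0$, the derivative $\pl_\eta:E_{k+1}\otimes\C\to E_k\otimes\C$ is onto.
\end{lemma}
\begin{proof}
Let $\mc R=\C[\xi]/(g^{ij}\xi_i\xi_j)$. The pairing $(\phi,a)\mapsto\phi(\pl)a(0)$ identifies the dual of $E_k\otimes\C$ with the part of degree $k$ of $(\mc R^n/\mc R\xi)\oplus\mc R$. The transpose of $\pl_\eta$ is multiplication by $\eta\cdot\xi$, and we must show that it is injective. Since $n\geq3$, $\mc R$ is a normal domain and the vertex of the cone has codimension at least two. Injectivity on $\mc R$ is then clear. If $(\eta\cdot\xi)v\in\mc R\xi$, then $v_i\xi_j=v_j\xi_i$. The quotients $v_i/\xi_i$ therefore define a regular function on the punctured cone. By normality it lies in $\mc R$, so $v\in\mc R\xi$.
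\end{proof}

\begin{lemma}\label{space}
Fix $N\geq2$ and a ball in $\R^n$. For small $\sigma$ there is a finite dimensional space $\mc V$ of solutions of the dilated equation near the closed ball, with a basis converging in $C^\infty$ as $\sigma\to0$, which has the following properties on the ball.
\begin{enumerate}
\item The spaces $\mc V^k(z)=\{u\in\mc V;\ Ju=O(|\cdot-z|^k)\}$ form smooth bundles, $\mc V^{N+1}=0$, and the leading part identifies $\mc V^k/\mc V^{k+1}$ with $E_k$ for $k\leq N$.
\item For every solution $u$ near $z$, the $N$-jet of $Ju$ at $z$ is that of an element of $J\mc V$.
\item The $2$-jets at $z$ of the elements of $\mc V$ are all the $2$-jets annihilated by $P$ at $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the limit operator. Its divergence free solutions are the divergence free harmonic fields, and the divergence of any solution is harmonic. For $p$ harmonic and homogeneous of degree $k$, there is a solution $u_p=c_1pz+c_2|z|^2\nabla p$ with $\dv u_p=p$. Indeed the conditions are
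\[2c_1+(2n+4k-4)c_2=-(\lambda+\mu)/\mu,\qquad(n+k)c_1+2kc_2=1,\]
and the determinant is not zero. Let $\mc V_0$ be spanned by the polynomial solutions of degree $\leq N$ and the $u_p$ with $k=N$. It has dimension $\sum_{k\leq N}\dim E_k$, and at every point the $N$-jet of $Ju$ determines $u\in\mc V_0$.

Define $\mc V$ by solving the Dirichlet problem for the dilated operator on a larger ball, with the boundary values of $\mc V_0$. For small $\sigma$ the $N$-jet map is still injective. Looking at leading parts shows that the $N$-jets of $Ju$, over all local solutions $u$, form a space of dimension at most $\sum_{k\leq N}\dim E_k$. Equality must hold, which gives (1) and (2). Property (3) holds for $\mc V_0$, and persists because the rank is lower semicontinuous.
\end{proof}

\subsection{Systems of finite type}
The next fact is well known, see \cite{Sm}.

\begin{lemma}\label{finite}
Let $\mc X$ be a first order linear operator between vector bundles whose principal symbol is injective at every non-zero complex covector. Let $\Omega$ be compact. There is an integer $d$ such that
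\[\|a\|_{C^j(\Omega)}\leq C_j\|\mc Xa\|_{C^{j+d}(\Omega)}\]
whenever each point of $\Omega$ is joined, by a segment in $\Omega$, to a point near which $a=0$. The constants are uniform for $\Omega$ in a fixed compact set and for $C^\infty$-small perturbations of $\mc X$.
\end{lemma}
\begin{proof}
By the Nullstellensatz, the module generated by the rows of the symbol at a point contains all vectors of homogeneous polynomials of some degree $d$. This is an open condition. Using a partition of unity, $\nabla^da$ is therefore a combination, with smooth coefficients, of derivatives of order $<d$ of $a$ and $\mc Xa$. Apply Gronwall's lemma to the $(d-1)$-jet of $a$ along the segments, and differentiate the identity for the higher derivatives.
\end{proof}

\section{Carleman estimate and continuation of kernels}

Call a smooth function $\varphi$ a \emph{weight} for $P$ if, for some metric conformal to $g$,
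\begin{equation}\label{weight}
\Hess\varphi(e,e)+\Hess\varphi(e',e')>0\quad\text{for all orthonormal pairs }e,e' .
\end{equation}

\begin{lemma}\label{carleman}
Let $D$ be a bounded open set and $\varphi$ a weight near $\overline D$. For each $\eps>0$ there are $C,\tau_0$ such that
\begin{equation}\label{carl}
\|e^{\tau\varphi}u\|_{H^3}\leq Ce^{\eps\tau}\|e^{\tau\varphi}Pu\|_{H^1},\qquad u\in C_c^\infty(D),\quad\tau\geq\tau_0 .
\end{equation}
The constants are uniform under $C^\infty$-small perturbations of the medium.
\end{lemma}
\begin{proof}
Where $d\varphi\neq0$, \eqref{weight} implies H\"ormander's condition for $\Delta_g$. His estimate \cite[Chapter 8]{Ho}
\[\tau^3\|e^{\tau\varphi}U\|^2+\tau\|e^{\tau\varphi}\nabla U\|^2\leq C\|e^{\tau\varphi}\Delta_gU\|^2\]
then holds for $U$ supported away from the critical points. It absorbs first order terms, so it holds for $\mc L$. For general $U\in C_c^\infty(D)$ we must add on the right the weighted $H^1$ norm of $U$ on an arbitrarily small neighbourhood of the critical points.

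We remove this term with a second weight, as in \cite{Bur}. Since a loss $e^{\eps\tau}$ is allowed, we may add a small linear function and assume that $\varphi$ is Morse. At each critical point $c$ choose a direction $e$ in which the Hessian is positive. Let $\varphi^\flat=\varphi\circ\Psi$, where $\Psi$ is $C^2$-close to the identity and is the translation by a small multiple $\delta e$ near $c$. Then $\varphi^\flat$ is a weight, with critical points $c-\delta e$, and
\[\varphi^\flat(c)>\varphi(c),\qquad\varphi(c-\delta e)>\varphi^\flat(c-\delta e).\]
When we add the two estimates, each extra term is absorbed by the left side of the other estimate. Taking $U=Ju$ and using \eqref{prolong} bounds $e^{\tau\varphi}u$ in $L^2$. Ellipticity of $P$ gives the $H^3$ bound, at the cost of a power of $\tau$.
\end{proof}

Let now $P_1,P_2$ be two elasticity operators. They act on matrix valued functions $K(z,z')$, with $P_1$ acting on $z$ and the first index, and $P_2$ on $z'$ and the second index. They commute. We call $K$ a \emph{mixed solution} if $P_1K=P_2K=0$. Mixed solutions are smooth, since $P_1+P_2$ is elliptic. They have the unique continuation property, by using it in each variable on product neighbourhoods.

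\begin{lemma}\label{koszul}
Suppose that $(P_j,\varphi_j,D_j)$ satisfy \eqref{carl}, and put $\varphi=\varphi_1(z)+\varphi_2(z')$. Let $f_1,f_2\in C_c^\infty(D_1\times D_2)$, and assume that $f_{12}:=P_2f_1-P_1f_2$ is supported in $\{\varphi\leq0\}$. Then on the set $\{\varphi>4\eps\}$, taken in a neighbourhood of $\overline D_1\times\overline D_2$, there is $u$ supported in $\overline D_1\times\overline D_2$ with
\[P_1u=f_1,\qquad P_2u=f_2,\qquad\|u\|_{L^2}\leq C(\|f_1\|_{C^4}+\|f_2\|_{C^4}).\]
If $\supp f_1\subset\{\varphi\leq a\}$ with $a\geq0$, then $u=0$ on $\{\varphi>a+4\eps\}$.
\end{lemma}
\begin{proof}
Give $H_0^3(D_j)$ and $H_0^1(D_j)$ the norms of $e^{\tau\varphi_j}u$, and write $\|\cdot\|_\tau$ for the resulting norms on their Hilbert tensor products. By \eqref{carl}, $P_1:H_0^3\to H_0^1$ is injective with closed range. Let $\Pi_\tau$ be the orthogonal projection on this range. Then $L_\tau=P_1^{-1}\Pi_\tau$ has norm $O(e^{\eps\tau})$. Both operators act in $z$, so they commute with $P_2$. For $u_\tau=L_\tau f_1\in H_0^3\otimes H_0^3$ we get
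\[P_2u_\tau-f_2=L_\tau f_{12},\qquad P_2(f_1-P_1u_\tau)=(1-\Pi_\tau)f_{12}.\]
We have $\|f_{12}\|_\tau=O(\tau^2)$ by the support assumption. Using \eqref{carl} for $P_2$, and the uniform equivalence of the norms with parameters $\tau$ and $\tau+1$, we find
\[\|P_2u_\tau-f_2\|_\tau+\|P_1u_\tau-f_1\|_\tau+\|u_{\tau+1}-u_\tau\|_\tau=O(e^{3\eps\tau}).\]
So $u_{\tau_0+k}$, extended by zero, converges in $L^2(\{\varphi>4\eps\})$ to a solution with the stated bound. The last assertion follows from $\|u_\tau\|_\tau=O(e^{(a+2\eps)\tau})$.
\end{proof}

We deduce an extension result of Hartogs--Lewy type.

\begin{lemma}\label{lewy}
Let $\Phi$ be smooth near $p_0=(z_0,z_0')$, with $\Phi(p_0)=0$ and $d\Phi(p_0)\neq0$. Suppose that there are weights $\varphi_j$ for $P_j$ such that $\varphi=\varphi_1+\varphi_2$ satisfies $\varphi(p_0)=0$ and $\Phi(p)\geq\varphi(p)+c|p-p_0|^2$ with $c>0$. Then every mixed solution $K$ defined in $\{\Phi>0\}$ near $p_0$ extends to a neighbourhood of $p_0$.
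\end{lemma}
\begin{proof}
Work in a small product of balls and let $a>0$ be much smaller. Let $\chi(\Phi)$ vanish for $\Phi\leq a/2$ and equal $1$ for $\Phi\geq a$. Let $\chi_1(\varphi)$ vanish for $\varphi\leq-2a$ and equal $1$ for $\varphi\geq-a$. The functions $f_j=\chi_1P_j(\chi K)$ are supported where $\varphi\leq a$ and $c|p-p_0|^2\leq3a$, and $f_{12}$ is supported in $\{\varphi\leq-a\}$. Apply Lemma \ref{koszul} to $\varphi+a$ with $\eps=a/8$. Then $\chi K-u$ is a mixed solution on $\{\varphi>-a/2\}$, equal to $K$ on $\{\varphi>3a/2\}$. A point of $\{\Phi>0\}$ close to $p_0$ is joined to the last set by a short segment in the direction $\nabla\Phi(p_0)$, along which $\Phi$ and $\varphi$ increase. So $\chi K-u=K$ at that point.
\end{proof}

\section{The transfer operator}\label{sectransfer}

The main step towards Theorem \ref{main} is the following local statement. Its proof ends in Section \ref{seclocal}.

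\begin{theorem}\label{local}
Let two media be given near $0\in\R^n$, with symmetric fundamental solutions $G_1,G_2$. Assume that the media agree for $z_n<0$, and that $G_1(z,z')=G_2(z,z')$ for $z_n,z_n'<0$. Then there is a diffeomorphism $F$ near $0$, equal to the identity for $z_n\leq0$, which pulls the second medium back to the first.
\end{theorem}

After a linear change of variables $g_1(0)$ is Euclidean. We replace the media by the dilated ones and $G_j$ by $\sigma^{n-2}G_j(\sigma z,\sigma z')$. We write $o(1)$ for quantities which tend to $0$ as $\sigma\to0$, with all their derivatives. Up to a smooth kernel, $G_j$ is a classical pseudodifferential kernel of order $-2$. Hence, uniformly in $\sigma$ on compact sets,
\begin{equation}\label{green}
|\pl^\alpha G_j|\leq C_\alpha|z-z'|^{2-n-|\alpha|},\qquad G_1-G_2=o(1)\ \text{ off the diagonal},
\end{equation}
because both kernels converge to the fundamental solution of the same constant operator.

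We also use the conformal coordinates
\[\zeta=\zeta_\infty+\jmath(z)(z-\zeta_\infty),\qquad\zeta_\infty=(0,\dots,0,-1),\qquad\jmath(z)=2|z-\zeta_\infty|^{-2}.\]
They send $\{z_n>0\}$ to the unit ball, $0$ to $-\zeta_\infty$ and $\infty$ to $\zeta_\infty$. On compact sets avoiding $\zeta_\infty$, the metrics $\jmath^2g_j$ converge to $|d\zeta|^2$. The media and the kernels agree outside the unit ball. Put
\[b=|\zeta-\zeta_\infty|^2/4,\qquad W=\{|\zeta|\leq2,\ b\geq1/8\},\qquad\Omega_s=\{|\zeta|\leq3/2,\ b\geq s\}\quad(1/4\leq s\leq1).\]
Note that $b\leq1$ on the unit ball and that $b=1$ at $z=0$.

\subsection{Construction of the mixed kernel}

\begin{proposition}\label{initial}
Let $R>0$. For small $\sigma$ there is a mixed solution $K$ near the set $\{z'\in W,\ R\leq|\zeta-\zeta'|\leq1/4\}$ such that $K-G_1=o(1)$, and $K=G_1$ for $|\zeta'|>1$. The kernels obtained for different $R$ agree on their common domain.
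\end{proposition}
\begin{proof}
Let $\chi(\zeta)$ vanish near the closed unit ball and equal $1$ for $|\zeta|\geq2$. Put $K_0=G_1+\chi(\zeta)(G_2-G_1)$. Then $K_0=G_1$ for $|\zeta'|>1$, and $K_0=G_2$ for $|\zeta|>2$. Off the diagonal, $P_1K_0$ and $P_2K_0$ vanish in both regions, and are $o(1)$ everywhere.

For a unit vector $\omega$ define, on $\{|\zeta|<4\}\setminus\{\zeta_\infty\}$,
\[\varphi_1=\omega\cdot\zeta+\eps_1\vartheta(\zeta),\quad\varphi_2=-\omega\cdot\zeta'+\eps_1\vartheta(\zeta'),\quad\vartheta=\log|\zeta-\zeta_\infty|+|\zeta|^2-20<0 .\]
The Hessian of the logarithm has non-negative trace on every $2$-plane. So on compact sets the $\varphi_j$ are weights for small $\sigma$. Choose $\eps_1>0$ so that $\varphi=\varphi_1+\varphi_2>R/2$ whenever $\omega\cdot(\zeta-\zeta')\geq3R/4$ and both points are at distance at least $1/100$ from $\zeta_\infty$. The set $\{\varphi\geq R/8\}$ avoids the diagonal, and on it both points stay at distance at least $2\delta>0$ from $\zeta_\infty$, for some $\delta$.

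Take $D_j=\{|\zeta|<3,\ |\zeta-\zeta_\infty|>\delta\}$ and $f_j=\chi_1(\varphi)P_jK_0$, where $\chi_1$ vanishes below $R/8$ and equals $1$ above $R/4$. Apply Lemma \ref{koszul} to $\varphi-R/4$ with $\eps=R/20$. We get a mixed solution $K_\omega=K_0-u$ on $\{\varphi>R/2\}$, with $u=o(1)$ by interior regularity, and $K_\omega=G_2$ for $|\zeta|>3$.

Given $(z,z')$, choose $\omega$ in a fixed finite set, making an angle less than $\pi/6$ with $\zeta-\zeta'$, and put $K=K_\omega$. To see that this does not depend on $\omega$ or $R$, take a ray from $\zeta$ which makes an angle less than $\pi/6$ with $\zeta-\zeta'$ and stays at distance at least $1/100$ from $\zeta_\infty$. Along it every admissible $K_\omega(\cdot,z')$ is defined, and is the unique continuation of $G_2(\cdot,z')$ from $\{|\zeta|>3\}$. If $|\zeta'|>1$, this continuation is $G_1(\cdot,z')$.
\end{proof}

Suppose that $K(\cdot,z')$ is defined outside a small ball around $z'$, and that $P_1u=0$ on a larger ball. Define
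\begin{equation}\label{defT}
Tu(z')=\int\big\langle K(z,z'),P_1(\chi u)(z)\big\rangle\,{\rm dv}_{g_1}(z),
\end{equation}
where $\chi=1$ near the small ball and is supported in the larger one. By Green's formula this does not depend on $\chi$. Keeping $\chi$ fixed as $z'$ varies shows that $P_2Tu=0$. With $G_1$ in place of $K$ we would get $u(z')$. So $T={\rm Id}+o(1)$ on solutions in balls of any fixed radius, and $T={\rm Id}$ for $|\zeta'|>1$.

\subsection{Normalization}
Let $\mc V$ be given by Lemma \ref{space} for the first medium, on a large ball. The integer $N$ will depend only on $n$. Define
\[A(z)\in{\rm Hom}(\mc V,\R^{n+1}),\qquad A(z)u=J_2Tu(z)=J_1u(z)+o(1).\]
Choose smooth sections $e_1,\dots,e_n$ of $\mc V^1$ such that the leading part of $e_i$ is $(0,p)$ with $p$ the $i$-th coordinate function. By the implicit function theorem, the equations $(A(w)e_i(z))_{n+1}=0$, $1\leq i\leq n$, have a unique solution $w=F(z)$ near $z$. We have $F={\rm Id}+o(1)$, and $F={\rm Id}$ outside the unit ball.

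From now on we compose all functions of the second variable with $F$, component by component, and keep the same notation. We also multiply $\mc L_2$ by a function $1+o(1)$. Writing $g=g_1$, we can thus arrange that
\begin{equation}\label{gauge}
(Ae_i)_{n+1}=0,\qquad\mc L_2A=0,\qquad\mc L_2=-(g^{ij}+h^{ij})\pl_i\pl_j+B^i\pl_i+B_0,\qquad\tr_gh=0 .
\end{equation}
For $k\geq1$, let $A_k(z)$ be the restriction of $A(z)$ to $\mc V^k(z)$. The tensor $h$ and the $A_k$ are $o(1)$, and they vanish outside the unit ball.

Let $A_0(z)$ be the matrix such that $A(z)u=A_0(z)J_1u(z)$ for $u$ in a smooth complement of $\mc V^1(z)$. For local solutions $u$, set
\[Su=J_2Tu-A_0J_1u .\]
This vanishes outside the unit ball. For $u\in\mc V$, it is $A_1$ applied to the projection of $u$ on $\mc V^1$. Write $|\cdot|_k$ for the size of the $k$-jet at a point. The quantity $\mc L_2Su=-\mc L_2(A_0J_1u)$ depends only on the $2$-jet of $J_1u$. So Lemma \ref{space}(2) gives, for every local solution,
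\begin{equation}\label{source}
|\mc L_2Su|\leq C|A_1|_2\,|J_1u|_2 .
\end{equation}

\subsection{Descent through the orders of vanishing}

\begin{proposition}\label{descent}
Uniformly for $1/4\leq s\leq1$,
\[\|h\|_{C^2(\Omega_s)}+\|A_1\|_{C^2(\Omega_s)}\leq o(1)\,\|A_N\|_{C^0(\Omega_s)}^{1/2}.\]
\end{proposition}
\begin{proof}
Let $1\leq k<N$, and let $e(z)$ be a smooth section of $\mc V^{k+1}$ with leading part $\beta$. Differentiating with respect to the base point $z$ shows that $\pl_je\in\mc V^k$, with leading part $-\pl_j\beta$, and that $\pl_i\pl_je\in\mc V^{k-1}$, with leading part $\pl_i\pl_j\beta$. Since $\beta$ is harmonic, $g^{ij}\pl_i\pl_je\in\mc V^k$. By the Leibniz rule, the identity $(\mc L_2A)e=0$ reads
\begin{equation}\label{leibniz}
2(g^{ij}+h^{ij})\pl_i(A\pl_je)-A(g^{ij}\pl_i\pl_je)-B^iA\pl_ie=h^{ij}A(\pl_i\pl_je)-\mc L_2(Ae).
\end{equation}
Let $A_k'$ be the restriction of $A$ to a smooth complement of $\mc V^{k+1}$ in $\mc V^k$, which we identify with $E_k$. Letting $\beta$ run over a frame of $E_{k+1}$, we obtain
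\begin{equation}\label{system}
\mc X_kA_k'=h^{ij}A(\pl_i\pl_je)+(\text{a second order operator applied to }A_{k+1}).
\end{equation}
Here $\mc X_k$ has order one. Its symbol at a covector $\xi$ is $A_k'\mapsto-2A_k'\circ\pl_\eta$, with $\eta^j=(g^{ij}+h^{ij})\xi_i$. By Lemma \ref{onto} it is injective for complex $\xi\neq0$. All coefficients converge in $C^\infty$ as $\sigma\to0$. Each point of $\Omega_s$ is joined within $\Omega_s$ to the exterior of the unit ball, by moving straight away from $\zeta_\infty$. So Lemma \ref{finite} applies.

For $k\geq2$ we have $\pl_i\pl_je\in\mc V^1$. Therefore, with norms on $\Omega_s$, for every $j$ there is $j'$ such that
\begin{equation}\label{step}
\|A_k\|_{C^j}\leq C\big(\|A_{k+1}\|_{C^{j'}}+\|h\|_{C^{j'}}\|A_1\|_{C^{j'}}\big).
\end{equation}

For $k=1$, first take $\beta=(0,p)$ with $p$ a harmonic quadratic form, and consider the last component of \eqref{leibniz}. Modulo $\mc V^2$, $\pl_je$ is a combination of $e_1,\dots,e_n$. By \eqref{gauge}, the first term of \eqref{leibniz} then involves only $A_2$. Moreover $(A\pl_i\pl_je)_{n+1}=\pl_i\pl_jp+o(1)$. As $h$ is trace free, we can solve these equations for $h$. We find that $h$ is a combination, with smooth coefficients, of $A_1'$, \emph{undifferentiated}, and of derivatives of order $\leq2$ of $A_2$. Substituting this in the right side of \eqref{system} changes $\mc X_1$ only by terms of order zero. Lemma \ref{finite} now gives $\|h\|_{C^2}+\|A_1\|_{C^2}\leq C\|A_2\|_{C^{j}}$ for some $j$.

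Put $Y_j=\|h\|_{C^j}+\|A_1\|_{C^j}$. Iterating \eqref{step} gives $Y_2\leq C(\|A_N\|_{C^j}+Y_j^2)$ for some $j$ depending on $N$. The domains $\Omega_s$ are uniformly Lipschitz, so interpolation yields
\[Y_j^2\leq CY_0Y_{2j}=o(1)Y_0,\qquad\|A_N\|_{C^j}\leq C\|A_N\|_{C^0}^{1/2}\|A_N\|_{C^{2j}}^{1/2}=o(1)\|A_N\|_{C^0}^{1/2}.\]
The term $o(1)Y_0$ is absorbed by the left side.
\end{proof}

\section{Estimate near the diagonal}\label{secdiag}

We shall choose, in this order, $\Theta$ large, $N$ large, a radius $r_0$ small, and $\sigma$ small. The constants implicit in $\lesssim$ and $O(\cdot)$ do not depend on $r_0$, on $\sigma$, or on the parameter $t$ below. The $o(1)$ terms may depend on $r_0$ but not on $t$.

\subsection{A family of negatively curved metrics}
Let $\varpi:\R\to(0,1]$ be smooth and non-increasing, with $\varpi(s)=1$ for $s\leq0$ and $\varpi(s)=1/s$ for $s\geq2$. Let $\chi_0$ be smooth and non-decreasing, equal to $0$ for $b\leq3/8$ and to $1$ for $b\geq1/2$. For $t\geq0$ put
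\[a_t(b)=t\,\varpi\big(t(\tfrac34-b)\big),\qquad f_t(b)=c_*\int_0^b\chi_0a_t,\qquad r=r_t=r_0e^{-|\zeta|^2-f_t(b)} .\]
We have $0\leq a_t'\lesssim a_t^2$, and $a_t\lesssim1$ for $b\leq1/2$. Integrating $(\log a_t)'\lesssim a_t$ gives $a_t\lesssim e^{f_t/10}$ if the constant $c_*$ is large enough. Hence
\begin{equation}\label{slow}
|\nabla\log r|\lesssim r^{-1/10},\qquad|\nabla^2\log r|\lesssim r^{-1/5}.
\end{equation}
The function $r_t$ is independent of $t$ for $b\leq3/8$. It tends to $0$ as $t\to\infty$ for $b\geq3/4$. Also $\sup_{\Omega_s}r\lesssim r(z)$ if $z\in W$ and $b(z)=s$.

Put $\hat g=r^{-2}\jmath^2g$. The function $f_t$ is convex and non-decreasing, and $b$ is strictly convex. So for small $\sigma$ the Hessian of $-\log r$ for the metric $\jmath^2g$ is at least $\jmath^2g$. The formula for a conformal change and \eqref{slow} show that the sectional curvatures of $\hat g$ satisfy
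\begin{equation}\label{curv}
-Cr^{9/5}\leq{\rm sec}(\hat g)\leq-r^2 .
\end{equation}
Let $\rho=\rho_t(z,z')$ be the $\hat g$-distance, and let $\ell=r(z')^{-1/10}$. By \eqref{slow}, on the ball $\rho(\cdot,z')\leq10\ell$ the metric $\hat g$ is, at the scale of that ball, $C^2$-close to a constant metric. So $\rho^2$ is smooth there and $r(z)$ is comparable to $r(z')$. Below, $r$ means $r(z')$.

Let $X,Y$ be tangent vectors at $z,z'$. Identify them by parallel transport along the geodesic, and let $\perp$ denote the components orthogonal to it. The second variation formula expresses $\Hess(\rho^2/2)$ at $(X,Y)$ as the index form of the Jacobi field with end values $X,Y$. By \eqref{curv} this gives
\begin{equation}\label{hess}
\Hess(\rho^2/2)\big((X,Y),(X,Y)\big)\geq c\big(|X-Y|^2+r^2\rho^2(|X_\perp|^2+|Y_\perp|^2)\big),
\end{equation}
with $c>0$ an absolute constant.

\subsection{The multiplier estimate}
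In this subsection all norms, derivatives and measures are those of $\hat g$. We assume
\begin{equation}\label{hsmall}
|h|_1\leq r^4\quad\text{on }W
\end{equation}
in the original coordinates. Put $\hat{\mc L}_j=(r/\jmath)^{(n+2)/2}\mc L_j(r/\jmath)^{-(n-2)/2}$, where $r/\jmath$ is evaluated in the variable on which $\mc L_j$ acts. By conformal covariance,
\begin{equation}\label{hat}
\hat{\mc L}_1=\Delta_{\hat g}+O(\eps_0r)\nabla+O(r^{9/5}),\qquad\hat{\mc L}_2=\Delta_{\hat g}-\hat h^{ij}\nabla_i\nabla_j+O(\eps_0r)\nabla+O(r^{9/5}).
\end{equation}
Here $|\hat h|+|\nabla\hat h|\lesssim r^4$, and $\eps_0$ is as small as we wish once $\Theta$ is large and $\sigma$ is small.

\begin{proposition}\label{morawetz}
Let $v(z,z')$ be smooth on $\{\rho\geq1\}$ and supported in $\{\rho\leq2\ell\}$, with $z'$ in a compact subset of the interior of $W$. If $\eps_0$ and $r_0$ are small, then
\[\int_{\rho>1}r^2\rho^{n-2}|v|^2\lesssim\int_{\rho>1}\rho^n\big(|\hat{\mc L}_1v|^2+|\hat{\mc L}_2v|^2\big).\]
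No condition is imposed at $\rho=1$.
\end{proposition}
\begin{proof}
The identities below are applied to each real component of $v$ and summed. Put $a=1+\hat h(d_{z'}\rho,d_{z'}\rho)$, and define on the product
\[\mathbf G=a\hat g^{-1}\oplus\big(-\hat g^{-1}-\hat h\big),\qquad\Box v=\dv(\mathbf G\,dv),\qquad Z=\mathbf G\,d(\rho^2/2).\]
The choice of $a$ gives $\mathbf G(d\rho,d\rho)=0$, that is $Z\rho=0$. With $w=\rho^{n-2}$, it follows that
\[\dv\Big(w(Zv)\mathbf G\,dv-\tfrac12w\,\mathbf G(dv,dv)Z\Big)=w(Zv)\Box v+\frac{w'}\rho(Zv)^2+wQ,\]
\[Q=-\tfrac12({\rm Lie}_Z\mathbf G)(dv,dv)-\tfrac12(\dv Z)\mathbf G(dv,dv).\]
The outward flux through $\rho=1$ has density $-(Zv)^2/|d\rho|\leq0$. Since $w'\geq0$, we obtain
\begin{equation}\label{basic}
\int_{\rho>1}wQ\leq\int_{\rho>1}w|Zv||\Box v| .
\end{equation}

Let $X=\nabla_zv$ and $Y=-\nabla_{z'}v$. Suppose first that $\hat h=0$. Then the first term of $Q$ is the left side of \eqref{hess}, and $|Zv|\leq\rho|X-Y|$. Moreover $\mathbf G(dv,dv)=|X|^2-|Y|^2$, and $\dv Z=O(r^{9/5}\rho^2)$ by Laplacian comparison. The presence of $\hat h$ changes $Q$ by $O(r^4\rho|dv|^2)$ and $Zv$ by $O(r^4\rho|dv|)$. Since $\rho\leq2r^{-1/10}$, we get
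\[Q\geq c\big(|X-Y|^2+r^2\rho^2|X_\perp|^2\big)-Cr^3\rho^2|dv|^2 .\]
By \eqref{hat},
\[\Box v=-a\hat{\mc L}_1v+\hat{\mc L}_2v+O(\eps_0r)|dv|+O(r^{9/5})|v| .\]
Let $H$ be the right side of the asserted inequality, and put
\[I=\int_{\rho>1}w\big(|X-Y|^2+r^2\rho^2|dv|^2+r^2|v|^2\big).\]
Then \eqref{basic} and the Cauchy--Schwarz inequality give
\begin{equation}\label{angular}
\int_{\rho>1}w\big(|X-Y|^2+r^2\rho^2|X_\perp|^2\big)\lesssim H+(\eps_0^2+r_0)I .
\end{equation}

It remains to control $\pl_\rho v$ and $v$. Fix $z'$ and work in the variable $z$. With $\tilde w=\rho(\rho^n-1)$, integrate the divergence of
\[\tilde w\,\pl_\rho v\,\nabla v-\tfrac12\tilde w|\nabla v|^2\nabla\rho .\]
There is no boundary term, since $\tilde w(1)=0$. The coefficient of $|\pl_\rho v|^2$ is
\[\tfrac12\big(\tilde w'-\tilde w\dv\nabla\rho\big)=\rho^n+\tfrac12(n-2)+O(r^{9/5}\rho^{n+2})\geq\tfrac12\rho^n .\]
The other terms are $O(\rho^n)|X_\perp|^2$ and $-\tilde w\,\pl_\rho v\,\Delta_{\hat g}v$. Thus
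\[\int\rho^n|\pl_\rho v|^2\lesssim\int\rho^n|X_\perp|^2+\int\rho^{n+2}|\Delta_{\hat g}v|^2 .\]
Integrating the divergence of $\rho^{n-1}|v|^2\nabla\rho$, whose outward flux at $\rho=1$ is non-positive, gives $\int\rho^{n-2}|v|^2\lesssim\int\rho^n|\pl_\rho v|^2$. Multiply these two inequalities by $r^2$ and integrate in $z'$. Using \eqref{hat}, \eqref{angular} and $|Y|\leq|X|+|X-Y|$, we obtain $I\lesssim H+(\eps_0^2+r_0)I$. The last term is absorbed.
\end{proof}

\subsection{Shrinking the radius}
Let $q\geq4$ be an exponent, which will depend only on $n$. Call $t$ \emph{admissible} if
\begin{enumerate}
\item[(i)] $K$ extends as a mixed solution to a neighbourhood of $\{z'\in W,\ \rho_t\geq1,\ |\zeta-\zeta'|\leq1/5\}$;
\item[(ii)] $|h|_2+|A_1|_2\leq r_t^q$ on $W$.
\end{enumerate}
The small balls $\{\rho_t(\cdot,z')\leq1\}$ are star-shaped about $z'$. So extensions for different values of $t$ agree on their common domain, and they define the same operator $T$.

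\begin{lemma}\label{improve}
One can choose $q$ and $N$, then $r_0$, then $\sigma$, so that every admissible $t$ satisfies $|h|_2+|A_1|_2\leq\frac12r_t^q$ on $W$.
\end{lemma}
\begin{proof}
In this proof $C_0$ is an exponent depending only on $n$, which we enlarge finitely many times before choosing $q$ and $N$. By (i), we may use in \eqref{defT} a cutoff supported in $\{\rho<1\}$. We can therefore apply $S$ to $G_1(z,\cdot)$ when $\rho(z,z')\geq1$. Define
\[\mc D(z,z')=J_1^{z}\big[S(G_1(z,\cdot))(z')\big],\qquad m(z')^2=\int_{2<\rho<3}|\mc D(z,z')|^2\,dz,\]
where $J_1^z$ acts in the variable $z$. The matrix $\mc D$ is smooth on $\{\rho\geq1\}$ and vanishes for $|\zeta'|>1$. For $b(z')\leq3/8$ we have $\mc D=o(1)$, by Proposition \ref{initial} with $R\ll r_0$. By \eqref{source}, \eqref{green} and (ii),
\begin{equation}\label{eqD}
\mc L_1\mc D=0,\qquad|\mc L_2\mc D|\lesssim r^{q-C_0}.
\end{equation}

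Let $u$ be a solution on $\{\rho\leq4\}$, and let $\chi$ equal $1$ for $\rho\leq2$ and be supported in $\{\rho<3\}$. On $\{\rho<2\}$ we have $u=\int\langle G_1(z,\cdot),P_1(\chi u)(z)\rangle\,{\rm dv}_{g}(z)$. Applying $S$ under the integral and using interior estimates for $u$ gives
\begin{equation}\label{boundS}
|Su(z')|\lesssim r^{-C_0}m(z')\sup_{\rho\leq4}|J_1u| .
\end{equation}
Let $N'\leq N$. By Lemma \ref{space} there is $u'\in\mc V$, with norm bounded by the $(N'-1)$-jet of $J_1u$ at $z'$, such that $J_1(u-u')=O(|\cdot-z'|^{N'})$. Use (ii) for $u'$ and \eqref{boundS} for $u-u'$. This gives
\[|Su(z')|\lesssim\big(r^q+r^{N'-C_0}m(z')\big)\|J_1u\|_{C^{N'}(\rho\leq4)} .\]
Now take $u=J_1^zG_1(z,\cdot)$ with $\ell/2\leq\rho(z,z')\leq4\ell$. By \eqref{green} its norm above is $O((r\ell)^{-N'-n})$, so
\begin{equation}\label{outer}
|\mc D(z,z')|\lesssim r^{-C_0}\big(r^{q-N'}+r^{N'/10}m(z')\big),\qquad\ell/2\leq\rho\leq4\ell .
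\end{equation}

Let $\theta(z')$ equal $1$ on $\Omega_{1/4}$ and be supported in the interior of $W$. Let $\psi$ equal $1$ on $[0,1]$ and vanish on $[2,\infty)$. We apply Proposition \ref{morawetz} to
\[v=\theta(z')\,\psi(\rho/\ell)\,\big((r/\jmath)(z)\,(r/\jmath)(z')\big)^{(n-2)/2}\,\mc D .\]
There are three kinds of terms on the right.
\begin{itemize}
\item The source term is bounded by \eqref{eqD}.
\item Derivatives of $\theta$ contribute only where $b(z')\leq1/4$, and give $o(1)$.
\item Derivatives of $\psi$ give terms in $\mc D$ and $\nabla\mc D$ on $\ell\leq\rho\leq2\ell$. By \eqref{eqD} and Caccioppoli's inequality in each variable, on $\hat g$-balls of radius $1$, their $L^2$ norms are controlled by \eqref{eqD} and \eqref{outer}.
\end{itemize}
The integral of $m^2$ over $W\setminus\Omega_{1/4}$ is $o(1)$ as well. Returning to Lebesgue measure costs a fixed power of $r$, and we obtain
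\[\int_Wr^{C_0}m^2\,dz'\lesssim\int_W\big(r^{N'/5-C_0}m^2+r^{2(q-N')-C_0}\big)\,dz'+o(1).\]
For each $t$ these integrals are finite. We now fix $C_0$ and take $N'=10C_0+5$ and $q=N'+C_0$. We then take $N\geq N'$ with $2N-3C_0\geq2q(n+2)$. For small $r_0$ the first term on the right is absorbed, and hence $\int_Wr^{C_0}m^2\lesssim1$.

On $\mc V^N(z')$ we have $A_N=S$, so \eqref{boundS} gives $|A_N|\lesssim r^{N-C_0}m$. Therefore
\[\int_Wr^{3C_0-2N}|A_N|^2\lesssim1 .\]
The function $A_N$ is uniformly Lipschitz. Given $z\in\Omega_{1/4}$, restrict the integral to a ball about $z$ whose radius is a small multiple of $\min(|A_N(z)|,r(z))$. This gives $|A_N|^2\min(|A_N|,r)^n\lesssim r^{2N-3C_0}$ at $z$, so $|A_N|\lesssim r^{2q}$ on $\Omega_{1/4}$.

If $|\zeta|\leq1$ and $b(z)=s\geq1/4$, Proposition \ref{descent} now yields $|h|_2+|A_1|_2\leq o(1)r(z)^q$ at $z$. For $b\leq1/4$ the same bound is immediate, since $r$ is comparable to $r_0$. Outside the unit ball the left side vanishes. It remains to take $\sigma$ small.
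\end{proof}

\begin{proposition}\label{orderzero}
With these choices, $h=0$ and $A_1=0$ on $W\cap\{b\geq3/4\}$.
\end{proposition}
\begin{proof}
We show that every $t\geq0$ is admissible, and then let $t\to\infty$ in (ii). The value $t=0$ is admissible for small $\sigma$, by Proposition \ref{initial}. The admissible set is open, by compactness and Lemma \ref{improve}.

Let $t$ be a limit of admissible values. Then (ii) holds, and $K$ is defined on $\{\rho_t>1\}$. We must extend it across a point $p_0$ with $\rho_t(p_0)=1$. If $b(z')\leq3/8$ or $|\zeta'|>1$, the extension is already known. Otherwise put $\Phi=(\rho_t^2-1)/2$. Choose $\varphi_1,\varphi_2$ so that $\varphi_1+\varphi_2$ has the same $1$-jet as $\Phi$ at $p_0$, and so that each has $\hat g$-Hessian
\[cr^2\big(|X_\perp|^2-|X|^2/4\big)\]
at its base point, with $c$ as in \eqref{hess}. By \eqref{hess}, $\Phi-\varphi_1-\varphi_2$ has a non-degenerate minimum at $p_0$. The trace of $\Hess\varphi_j$ on any $2$-plane is at least $cr^2/2$. Passing to the metric dual to $\hat g^{-1}+\hat h$ changes this trace by $O(r^4)$. So $\varphi_j$ is a weight for $P_j$, and Lemma \ref{lewy} applies. The local extensions agree on a thin collar of $\{\rho_t=1\}$ by unique continuation. This proves (i).
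\end{proof}

\section{Identifying the manifold and the coefficients}\label{secident}

\subsection{End of the proof of Theorem \ref{local}}\label{seclocal}
We work in a small ball around $z=0$, where Proposition \ref{orderzero} applies. We now pull the second medium and its solutions back by $F$ as tensors. Since $h=0$, we have $g_2=e^{2w}g_1$ for some function $w$. Since $A_1=0$, for $u\in\mc V$ the value of $(Tu,\dv_2Tu)$ at a point depends linearly on the value of $(u,\dv_1u)$ at that point. In particular
\[Tu=\alpha u+\beta\dv_1u,\]
for a matrix field $\alpha$ close to the identity and a vector field $\beta$.

Let $u\in\mc V^1(z)$ have leading part $(a,p)$. Then
\[0=\dv_2Tu(z)=\tr(\alpha\,\pl a)+\Theta^{-1}\pl_\beta p .\]
Here $p$ is any linear form and $\pl a$ is any trace free matrix. Hence $\beta=0$ and $\alpha$ is a positive scalar.

Thus $P_2(\alpha u)=0$ for $u\in\mc V$. By Lemma \ref{space}(3), $P_2\alpha=RP_1$ for a matrix field $R$. The symbols of both $P_j$ at $\xi$ act as non-zero scalars on $\ker\xi$. So every vector is an eigenvector of $R$, and $R$ is scalar. For compactly supported $u,v$ we then have $\mc E_2(\alpha u,\alpha v)=\mc E_1(u,R'v)$, with $R'$ a scalar function. The left side is symmetric, so $R'$ commutes with $P_1$ and is constant. It equals $1$ for $z_n<0$. Therefore
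\begin{equation}\label{energy}
\mc E_2(\alpha u,\alpha u)=\mc E_1(u,u).
\end{equation}

Let $Du$ be the trace free part of $\Def u$, viewed as an endomorphism. It is conformally invariant, and the energy density is $2\mu|Du|^2+\kappa(\dv u)^2+V|u|^2$. The principal symbols in \eqref{energy} give
\begin{equation}\label{moduli}
\alpha^2e^{nw}\mu_2=\mu_1,\qquad\alpha^2e^{nw}\kappa_2=\kappa_1 .
\end{equation}
From here on we use the first medium and drop its index. Put $X=\nabla\log\alpha$ and $Y=X+n\nabla w$, so that $\dv_2(\alpha u)=\alpha(\dv u+\langle u,Y\rangle)$. Then \eqref{energy} becomes
\[\int\big(4\mu\langle Du,u\otimes X\rangle+2\kappa\langle u,Y\rangle\dv u+\mc Z(u,u)\big)=0,\]
where $\mc Z$ is a multiple of $g$ plus a tensor quadratic in $(X,Y)$. We have
\[4\langle Du,u\otimes X\rangle=X(|u|^2)+2\langle\nabla_uu,X\rangle-\tfrac4n\langle u,X\rangle\dv u .\]
Integrating by parts, and modifying the multiple of $g$ in $\mc Z$, we get
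\[\int\Big(2\big\langle u,\kappa Y-(1+\tfrac2n)\mu X\big\rangle\dv u-2\langle\nabla_u(\mu X),u\rangle+\mc Z(u,u)\Big)=0 .\]
The operator associated with $\int\langle u,\Xi\rangle\dv u$ has first order symbol proportional to $\Xi\otimes\xi-\xi\otimes\Xi$. Hence $\kappa Y=(1+\frac2n)\mu X$. The remaining form has order zero, and so vanishes pointwise. Its trace free part says that $D(\mu X)$ is a linear function of $X$ with smooth coefficients.

The symbol of $D$ is injective at complex covectors $\eta\neq0$. Indeed $\eta\otimes X+X\otimes\eta$ has rank at most $2<n$, so it is a multiple of the identity only if it vanishes, and then $X=0$. Since $X=0$ for $z_n<0$, Lemma \ref{finite} gives $X=0$. Then $Y=0$, so $\alpha=1$ and $w=0$. By \eqref{moduli} and \eqref{energy} the two media coincide. \qed

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{boundary} in the Appendix, the two media have the same Taylor series along $\Gamma$ in suitable collar coordinates $(y,x)$, $x\geq0$. Choose a small non-negative bump function $\phi(y)$ supported in $\Gamma$, with $\Gamma'=\{\phi>0\}$ connected. Attach to both manifolds the cap $E=\{-\phi(y)<x<0\}$, with the same smooth extension of the coefficients. If $\phi$ is small in $C^\infty$, the Dirichlet problems on the extended manifolds $\tilde M_j$ are still uniquely solvable. Let $G_j$ be their Green kernels.

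Solve the first Dirichlet problem with a source in $E$. The trace of the solution on $\pl M_1$ is supported in $\Gamma$. Keep this solution on $E$, and on $M_2$ take the $P_2$-solution with the same trace. The tractions agree on $\Gamma$, so the result solves the second Dirichlet problem. Hence $G_1=G_2$ on $E\times E$.

Fix a small ball $U_0$ with closure in $E$. By unique continuation and the singularity of $G_j$ at its pole, we have:
\begin{itemize}
\item[$(*)$] for distinct interior points $z_1,z_2$ and covectors $\xi_1,\xi_2$ at these points, $\xi_1G_j(z_1,\cdot)+\xi_2G_j(z_2,\cdot)$ vanishes on $U_0$ only if $\xi_1=\xi_2=0$.
\end{itemize}
Consider the interior points of $\tilde M_1$ near which there is a local diffeomorphism $F$ into the interior of $\tilde M_2$ that pulls back the second medium to the first and satisfies
\begin{equation}\label{match}
dF(z)\,G_1(z,w)=G_2(F(z),w),\qquad w\in U_0 .
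\end{equation}
These points form an open set containing $E$. Let $U$ be its component containing $E$. By $(*)$ the local maps agree on overlaps and define an injective map $F$ on $U$, equal to the identity on $E$. Unique continuation in $w$ then gives $G_1=F^*G_2$ on $U\times U$.

Suppose that $U$ is not the whole interior. Then there is a small convex geodesic ball $B\subset U$ with an interior point $z_*\in\pl B\setminus U$. As $F$ is a local isometry, $F(z)$ has a limit when $z\to z_*$ in $B$. If this limit were on $\pl\tilde M_2$, then \eqref{match} would give $G_1(z_*,\cdot)=0$ on $U_0$, contradicting $(*)$. So the limit is an interior point.

For $z_0\in B$ close to $z_*$, the map $\exp_{F(z_0)}\circ\,dF(z_0)\circ\exp_{z_0}^{-1}$ is a diffeomorphism near $z_*$ and equals $F$ on $B$ there. Pull back the second medium and $G_2$ by this map, and flatten $\pl B$. The hypotheses of Theorem \ref{local} are satisfied. We obtain an extension of $F|_B$ to a connected neighbourhood of $z_*$ which identifies the media. It satisfies \eqref{match} by unique continuation in $z$. Thus $z_*\in U$, a contradiction.

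So $F$ is defined on the whole interior. Exchanging the two manifolds gives a map in the other direction, which is the inverse of $F$ by $(*)$. An isometry of the interiors preserves the distance to the boundary and the normal geodesics, so it extends smoothly to the boundary. Since $F$ is the identity on $E$, it restricts to an isometry $M_1\to M_2$ which identifies the media and is the identity on $\Gamma'$.

Finally, let $f$ be supported in $\Gamma$. The $P_1$-solutions with boundary values $f$ and $F^*f$ have the same displacement on $\Gamma'$. They have the same traction there, because $\mc N_1F^*f=F^*\mc N_2f$. So they coincide, and $F^*f=f$. As $f$ is arbitrary, $F|_\Gamma={\rm Id}$. \qed

\section{Appendix: boundary determination}

For a known metric and $V=0$ the following result is in \cite{NU2,TL}.

\begin{proposition}\label{boundary}
Under the hypotheses of Theorem \ref{main}, $\mu_1=\mu_2$ on $\Gamma$. In the boundary normal coordinates of the metrics $\tilde g_j=\mu_j^{2/n}g_j$, the two media have the same Taylor series along $\Gamma$.
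\end{proposition}
\begin{proof}
Use boundary normal coordinates $z=(y,x)$, at first those of $g_j$. Freeze the coefficients at a point of $\Gamma$, where we may suppose that the metric is Euclidean. For a unit tangential covector $\xi$ put $\theta=(i\xi,-1)$. The frozen principal part has exactly one decaying solution with boundary value $ae^{i\xi\cdot y}$, for each $a\in\C^n$. If $a\cdot\theta=0$, it is $ae^{\theta\cdot z}$ and is divergence free. Otherwise its divergence, being harmonic, is a non-zero multiple of $e^{\theta\cdot z}$.

Take boundary values $\chi(y)a(y)e^{i\xi\cdot y/\sigma}$, with $\chi$ supported near the point. Solving the frozen ordinary differential equations order by order gives approximate solutions
\[\chi_1(x)e^{i\xi\cdot y/\sigma}\sum_l\sigma^lw_l(x/\sigma,y),\]
with errors of any prescribed order in $\sigma$. Here $\chi_1$ is a cutoff, the $w_l$ decay exponentially in $x/\sigma$, and $w_0$ is the frozen solution. If $u_j$ is such an approximate solution for $P_j$, Green's formula and the equality of the data show that $(\mc E_1-\mc E_2)(u_1,\bar u_2)$ is negligible. Its leading term in $\sigma$ must vanish for every $\chi$. Consequently, at each point, the leading part of $\mc E_1-\mc E_2$, integrated in $x$, vanishes on pairs of frozen solutions.

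Divergence free solutions give $\mu_1=\mu_2$ on $\Gamma$. Solutions with non-zero divergence then give $\kappa_1=\kappa_2$ on $\Gamma$. We may therefore pass to the normal coordinates of $\tilde g_j=dx^2+\gamma_j$, which induce the given identification of the $TM_j|_\Gamma$. With $\psi=-\log\mu$, $\beta=\kappa/\mu$ and $\tilde V=\mu^{-1-2/n}V$,
\[\mc E(u,u)=\int\Big(2\tr(Du)^2+\beta\big(\dv_{\tilde g}u+d\psi(u)\big)^2+\tilde V|u|_{\tilde g}^2\Big)\,{\rm dv}_{\tilde g}.\]
Suppose that for some $k\geq1$, up to terms vanishing to one more order,
\[\gamma_1-\gamma_2=x^kL,\quad\psi_1-\psi_2=x^k\psi',\quad\beta_1-\beta_2=x^k\beta',\quad\tilde V_1-\tilde V_2=x^{k-2}V',\]
where $V'=0$ if $k=1$. This is true for $k=1$. We show that $L,\psi',\beta',V'$ all vanish, by examining the term of order $\sigma^{k-1}$.

A variation $H=x^kL$ of the flat metric changes the volume density by the factor $1+\frac12\tr H$. It changes the endomorphism $\Def u$ by
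\[\tfrac12\big(u\cdot\nabla H+[(\nabla u)^T,H]\big),\qquad(\nabla u)^i_j=\pl_ju^i .\]
On a pair of divergence free solutions the term containing $\beta$ does not contribute. Divide by $I_k=\int_0^\infty x^ke^{-2x}dx$, and note that $\int_0^\infty kx^{k-1}e^{-2x}dx=2I_k$. Put $c=I_{k-2}/I_k$ if $k\geq2$, and $c=1$ if $k=1$.

For $u=\theta e^{\theta\cdot z}$ we have $|u|^2=2e^{-2x}$ and $\tr(Du\,D\bar u)=4e^{-2x}$. The variation of this trace is $kx^{k-1}L(\xi,\xi)e^{-2x}$. For $u=\eta e^{\theta\cdot z}$, with $\eta$ a unit tangential vector orthogonal to $\xi$, we have $|u|^2=\tr(Du\,D\bar u)=e^{-2x}$. The variation of the trace is $x^k(L(\eta,\eta)-\frac12L(\xi,\xi))e^{-2x}$. These two solutions give
\[4L(\xi,\xi)+4\tr L+2cV'=0,\qquad2L(\eta,\eta)-L(\xi,\xi)+\tr L+cV'=0 .\]
By the first equation $L=l\,{\rm Id}$ for a scalar $l$. The equations become $2nl+cV'=0$ and $nl+cV'=0$, so $L=0$ and $V'=0$.

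Next pair $u=\theta e^{\theta\cdot z}$ with a solution $v$ such that $\dv v=e^{\theta\cdot z}$. The only term left is $-2\beta\psi'I_k$, so $\psi'=0$. Pairing $v$ with itself gives $\beta'I_k=0$. This completes the induction, and $(\tilde g,\psi,\beta,\tilde V)$ determines the medium.
\end{proof}

\end{document}
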